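\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}

\title{\Large\bf Kerov's Central Limit Theorem for Conjugacy Classes:\\
from Random Permutations to Random Involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the Robinson--Schensted diagram of a uniform element of
any conjugacy class of $S_N$ with $o(N)$ fixed points. It covers smooth linear statistics, and
the maximal length of a $k$-increasing subsequence for $k$ proportional to $\sqrt N$. The
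fluctuations about the mean depend on the class only through the proportion $\theta$ of symbols
lying in 2-cycles. For $\theta=0$, for instance for a product of 3-cycles, they are given by
Kerov's Gaussian process. For $\theta=1$, which includes involutions with a prescribed number
of fixed points, the covariance is doubled. In between, the excess is a noise correlation of
the Plancherel model. The proof uses no formula for the law of the diagram in the class. It
shows that, to leading order, Greene's invariants fluctuate as sums of local contributions.
\end{abstract}

\section{Introduction}

For $\pi\in S_N$, let $L^{(k)}(\pi)$ be the largest size of a union of $k$ increasing
subsequences. By Greene's theorem \cite{Gr}, the differences $\lambda_k=L^{(k)}-L^{(k-1)}$ are the
rows of the Robinson--Schensted diagram $\lambda$. We begin with what is known when $\pi$ is
uniform in $S_N$.

The first row has Tracy--Widom fluctuations \cite{BDJ}. The whole diagram, scaled by $\sqrt N$,
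has a limit shape \cite{LS,VK}: for $0<\phi<\pi$, the row with index $\kappa(\phi)\sqrt N$ has
length asymptotic to $\iota(\phi)\sqrt N$, where
\[
\kappa(\phi)=\frac2\pi(\sin\phi-\phi\cos\phi),\qquad \iota(\phi)=\kappa(\phi)+2\cos\phi .
\]
To describe the fluctuations about this shape, put
\begin{equation}\label{Tf}
T_f=\sum_{(i,j)\in\lambda}f\Big(\frac{j-i}{\sqrt N}\Big),\qquad
\sigma^2(f)=\sum_{\nu\ge2}\frac1\nu
\Big(\frac2\pi\int_0^\pi f(2\cos u)\sin \nu u\,\sin u\,du\Big)^2 .
\end{equation}
Kerov's central limit theorem \cite{Ke}, \cite[Theorem 7.1]{IO} states that for polynomial $f$,
after a deterministic centring, $T_f/\sqrt N$ converges to a normal law of variance
$\sigma^2(f)$.

A random involution with a prescribed number of fixed points is a uniform element of a conjugacy
class. Its first row was analysed by Baik and Rains \cite{BR}. Forrester, Nagao and Rains
\cite{FNR} found the joint law of its first $l$ rows, which exhibits orthogonal and symplectic
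random matrix statistics in place of unitary ones. The change of symmetry is also visible
globally. M\'eliot \cite{Me} proved Kerov's theorem for a uniform involution, with twice the
covariance, and the theorem of Do\l\k{e}ga and F\'eray \cite{DF} on Jack measures covers
involutions without fixed points. All these results start from an exact formula for the law
of $\lambda$.

No such formula is available for a general class. Kammoun \cite{Ka} compares a permutation with
a uniform one by merging its cycles. This changes $L^{(k)}$ by at most a constant times the number
of cycles, so it transfers Kerov's theorem when there are $o(\sqrt N)$ cycles. Dubach \cite{Du}
proved Kammoun's conjecture that the limit shape is the same for all classes with $o(N)$ fixed
points. Our aim is to find the fluctuations in the same generality, and so to decide which
classes behave like uniform permutations and which like involutions.

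By a \emph{statistic} $T$ we mean a fixed finite linear combination of quantities of two kinds:
\begin{itemize}
\item $T_f$, where $f\in C^1(\mathbb R)$ and $f'$ has compact support;
\item $L^{(k_N)}$, where $k_N/\sqrt N\to\kappa(\phi)$ for some $\phi\in(0,\pi)$.
\end{itemize}
Its \emph{symbol} is the same linear combination of the functions $f$ and
$\mathbf 1_{(2\cos\phi,\infty)}$.

Let the class have $m_1$ fixed points and $m_2$ 2-cycles, and put $n=N-m_1$. Let $\Pi$ be a
Poisson process of unit intensity on $[0,\sqrt n]^2$. It defines a permutation, and so a value
$T(\Pi)$. Subtract from $T(\Pi)$ its orthogonal projection on $|\Pi|-n$, and let $n\,w_d$ be the
variance of the $d$th Wiener--It\^o component of the result.

\begin{thm}\label{main}
Let $\pi$ be uniform in a conjugacy class of $S_N$ with $m_1=o(N)$ and
$2m_2/N\to\theta\in[0,1]$. Let $T$ be a statistic with symbol $f$, and put
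\[
v_N=\sum_{d\ge1}(1+\theta^d)\,w_d .
\]
Then $\sum_dw_d\to\sigma^2(f)$, $\ \Var T(\pi)/N-v_N\to0$, and for every real $u$
\[
\E\exp\Big(iu\,\frac{T(\pi)-\E T(\pi)}{\sqrt N}\Big)-e^{-v_Nu^2/2}\longrightarrow0 .
\]
In particular the limit law is normal, with variance $\sigma^2(f)$ if $\theta=0$ and
$2\sigma^2(f)$ if $\theta=1$.
\end{thm}

Since linear combinations are allowed, the theorem also gives all joint laws. For
$k$-increasing subsequences it has the following consequence.

\begin{cor}\label{maincor}
Let $m_1=o(N)$ and $k_N/\sqrt N\to\kappa(\phi)$. Then $(L^{(k_N)}-\E L^{(k_N)})/\sqrt N$ converges
to the centred normal law of variance
\[
\frac1{\pi^2}\sum_{\nu\ge2}\frac1\nu
\Big(\frac{\sin(\nu-1)\phi}{\nu-1}-\frac{\sin(\nu+1)\phi}{\nu+1}\Big)^2
\]
if and only if $m_2=o(N)$.
\end{cor}

Two things are not proved here. We centre by the exact mean, and do not evaluate that mean to
precision $o(\sqrt N)$. Also, for $0<\theta<1$ we do not show that $v_N$ converges. Its limit
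points lie between $\sigma^2(f)$ and $(1+\theta)\sigma^2(f)$.

\section{Chains and Antichains}

\subsection{Strategy}

We represent $\pi$ by points in a square, as in \cite{BR,Du}. In a small box these points look
Poissonian. The local structure is known to determine the limit shape \cite{Sj,Du}, with an error
$o(N)$. We need precision $o(\sqrt N)$, and will show that at this precision $L^{(k)}$ is, up to a
constant, a sum of functions of the points in small boxes.

For other optimization problems such statements are proved by stabilization \cite{KL,PY}, that
is, by showing that an added point has a local effect. Here an added point may reroute the
optimal subsequences over a long distance, and we argue differently. Take two configurations
that agree near a box of side $\ell$, and insert beside the box a tiny cluster whose diagram is
a staircase with $s$ rows. The cluster has about $s^2/2$ points, yet its effects on the two
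configurations agree up to $O(s)$. If $s$ is a large multiple of $\ell$, it also screens the box,
making the optimum depend on the points in the box in a trivial way. So the difference of the two
optima depends on the box only up to $O(\ell)$. In the plane this is the size of a Gaussian
fluctuation, and the argument of Aizenman and Wehr \cite{AW} improves it to $o(\ell)$.

This argument needs points that can be moved freely, whereas each point of a cycle is tied to
two others. We show that points near the sides of the square have a predictable effect. A point
whose two neighbours in its cycle lie there is then effectively free.

The present section is deterministic. Throughout the paper, $C$ and $c$ are positive constants
that may change from line to line.

\subsection{Duality}

A \emph{configuration} $\omega$ is a finite subset of $\mathcal S=[0,\sqrt n]^2$ with distinct
abscissae and distinct ordinates. We write $\omega+G$ for a union. A \emph{chain} is an increasing
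subset and an \emph{antichain} is a decreasing one. Given a nondecreasing sequence $p_i$ in
$\{0,1,\dots,\infty\}$, define
\[
F(\omega)=\sum_i(\lambda_i-p_i)_+,\qquad P(k)=\sum_{i\le k}p_i,\qquad P^*(j)=\sum_i(j-p_i)_+ .
\]
Two choices will be used. Taking $p_i=0$ for $i\le k$ and $p_i=\infty$ for $i>k$ gives
$F=L^{(k)}$. Taking $p_i=(i+a)_+$ gives the number $A_a$ of squares $(i,j)\in\lambda$ with $j-i>a$.
We say that $F$ has \emph{angle} $\phi$ if $k/\sqrt n\to\kappa(\phi)$, respectively
$a/\sqrt n\to2\cos\phi$.

The letter $U$ will denote a family of $k$ disjoint chains, and $V$ a family of $j$ disjoint
antichains. Empty members are allowed, and $|U|$, $|V|$ count points. Put $\val U=|U|-P(k)$ and
$\val V=|V|-P^*(j)$. Greene's theorem for rows and for columns gives
\[
F(\omega)=\max_U\val U,\qquad |\omega|-F(\omega)=\max_V\val V .
\]
Maximizers are called \emph{optimal}. Say that a chain \emph{misses} an antichain if they have no
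common point. Since they have at most one, and $P(k)+P^*(j)\ge kj$,
\begin{equation}\label{gap}
\begin{split}
\gap(U,V)&:=|\omega|-\val U-\val V\\
&\ \ge\ \#\{\text{points not in }U\cup V\}+\#\{\text{pairs that miss}\}.
\end{split}
\end{equation}
This is the duality of \cite{Fr}. We record its immediate consequences.
\begin{itemize}
\item[(a)] Adding a point raises each of $F$ and $|\omega|-F$ by $0$ or $1$.
\item[(b)] An optimal pair $(U,V)$ has gap zero. Deleting a point outside $V$ lowers $F$ by one, and
deleting a point outside $U$ leaves $F$ unchanged. In both cases the pair remains optimal.
\item[(c)] If $U_1$ is optimal for $\omega+G$ and $V$ is optimal for $\omega$, then
$\gap(U_1\cap\omega,V)\le|G|$ in $\omega$. The same holds with chains and antichains exchanged.
\end{itemize}
Reflection in a horizontal or vertical line exchanges chains with antichains, and $F$ with a
functional of the same form equal to $|\omega|-F$. Every statement below thus has a \emph{dual}.

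We draw each chain on an up-right path, and each antichain on a down-right path. These paths join
opposite corners of $\mathcal S$ and consist of finitely many axis-parallel segments. The drawing
is part of the family, and rectangles are taken in general position with respect to it. The
\emph{traffic} of a rectangle $\mathcal R$ is the number of paths of $U$ and $V$ that cross one of
its short sides. Any other path that enters $\mathcal R$ \emph{traverses} it, from one long side to
the other. An up-right path and a down-right path have connected intersection, so:
\begin{itemize}
\item[(d)] A path that traverses $\mathcal R$, and a path of the other kind that joins the short
sides within $\mathcal R$, meet inside $\mathcal R$ and nowhere else.
\end{itemize}
A rectangle of area $A$ is \emph{typical} if it contains at least $A/2$ points of $\omega$, and no
chain or antichain of more than $3\sqrt A$ points. Counting points gives:
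\begin{itemize}
\item[(e)] If all but at most $A/4$ of the points in a typical rectangle lie in $U\cup V$, then at
least $\sqrt A/12$ paths enter it.
\end{itemize}

\subsection{Staircases}

Fix $\omega$ and an optimal pair $(U,V)$. Let $W$ be large and put $\delta=W^{-2}$. A location $z$
is \emph{tame} if the following two conditions hold.
\begin{itemize}
\item The rectangle $z+[-\sqrt W,\sqrt W]\times[1,W]$ and its three rotations about $z$ are typical,
and each has traffic at most $W^{2/3}$.
\item The cross formed by $z+[-\delta,\delta]\times[-W,W]$ and its rotation contains no point of
$\omega$.
\end{itemize}
We shall insert points near $r$ locations $z_q$, where $r=1$ or $2$. If $r=2$, both coordinates of
$z_1-z_2$ are assumed to be large compared with the other lengths involved.

A \emph{block} at $z$ is a configuration in a square about $z$ so small that the horizontal and
vertical strips through the square contain no other points. Every Young diagram is the diagram of
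a union of \emph{runs}, by which we mean chains, one for each row, placed so that each lies to the
south-east of the one before. The order of the runs is immaterial.

\begin{lemma}\label{blur}
Let $G$ consist of blocks at the $z_q$. Then $F(\omega+G)-F(\omega)$ depends only on the diagrams of
the blocks, and rises by $0$ or $1$ when a square is added to one of them. If $W$ exceeds an
absolute constant and the $z_q$ are tame, then any set of at most $W^{2/3}$ points in the squares
$z_q+[-\delta,\delta]^2$ has the same effect on $F$ as blocks with the same diagrams.
\end{lemma}

\begin{proof}
Consider one block $G$ at $z$, absorbing any other into $\omega$. A family in $\omega+G$ consists of
a family in $\omega$, some number $i$ of whose chains can be extended through $z$, together with $i$
chains in $G$. So $G$ enters only through the numbers $L^{(i)}(G)$. Representing diagrams by runs,
the second assertion follows from (a).

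For the last assertion, contract $G$ to blocks in such a way that order relations change one at a
time. Consider two positions of $G$ that differ only in that $y\in G$ and $p\in\omega$ are
comparable in the first and incomparable in the second. The corresponding values satisfy
$F_1\ge F_2$. Suppose that $F_1>F_2$. Then an optimal $U_1$ for the first position has $y$ and $p$
in one chain, and an optimal $V_2$ for the second has them in one antichain.

The points $y$ and $p$ are adjacent in one coordinate. By tameness, $p$ lies beyond the end of an
arm of the cross. Hence the paths of this chain and this antichain both join the short sides of one
of the four rectangles, and neither has a point of its own inside it. By (c), (d) and
\eqref{gap}, at most $|G|$ paths of $V$ and at most $|G|$ paths of $U$ traverse the rectangle. So at
most $3W^{2/3}$ paths enter it. Its area is about $2W^{3/2}$, which contradicts (e).
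\end{proof}

The \emph{staircase} of order $t$ is the diagram $(t,t-1,\dots,1)$. Let $g_t$ be the increase of $F$
caused by a block with this diagram at each location. For a set $S$ of locations, let $\Delta_t^S$
be the further increase when the order is raised to $t+1$ at the locations in $S$.

\begin{lemma}\label{twin}
Let $G$ consist of runs of lengths $1,\dots,t$ at each location. Assume that these form blocks, or
that they lie in the squares of Lemma~\ref{blur} at tame locations, with $2|G|\le W^{2/3}$.
\begin{itemize}
\item[(i)] If an optimal chain family for $\omega+G$ meets $a_q$ of the runs at $z_q$, then
$\Delta_t^S\ge\sum_{q\in S}a_q$.
\item[(ii)] If an optimal antichain family for $\omega+G$ contains all but at most $a_q$ of the runs
at $z_q$, then $\Delta_t^S\le\sum_{q\in S}(a_q+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In each run that is met, at each location in $S$, choose a point of the family and add a new
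point immediately to its north-east. The chains can take all the new points. The new diagrams lie
inside the staircase of order $t+1$, so Lemma~\ref{blur} gives the claim.

(ii) If $a_q<t$, the family contains a run of some length $b\ge t-a_q$. Add a new point immediately
to the south-east of each point of that run. The antichains can take all the new points, so $F$ does
not increase. The diagram has acquired an extra row of length $b$, and is now $t+1-b\le a_q+1$
squares short of the staircase of order $t+1$. If $a_q\ge t$, the original diagram is already within
$a_q+1$ squares of it. Apply Lemma~\ref{blur} again.
\end{proof}

\subsection{Screening}

The next lemma is an instance of a standard exchange argument in discrete convexity \cite{Mu}.

\begin{lemma}\label{stable}
Let $G$ consist of blocks made of $b$ runs in all. There is an optimal chain family $U_0$ for
$\omega+G$ such that any horizontal or vertical segment is crossed by at most $b$ more paths of
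$U_0$ than of $U$.
\end{lemma}

\begin{proof}
A run can be treated as one point whose weight is its length. It is therefore enough to add one
weighted point $y$ to a weighted configuration.

Encode a family by its height function $h$, the number of paths passing below a location. Up to an
additive constant, height functions are the integer functions on the faces of a rectangular grid
that are nonincreasing to the right and nondecreasing upwards. Take the grid to contain all points
as vertices. The best value of a family with height function $h$ is
\[
\sum_p\operatorname{weight}(p)\min\big(1,h(p^{\rm NW})-h(p^{\rm SE})\big)
-P\big(h({\rm NW})-h({\rm SE})\big).
\]
Here $p^{\rm NW},p^{\rm SE}$ are faces adjacent to $p$, and NW, SE are the corner faces. This is a
sum of concave functions of increments of $h$.

Let $h$ be optimal without $y$, and $h'$ optimal with $y$. If $h$ covers $y$, or $h'$ does not, then
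$h$ remains optimal. Otherwise choose $v$ with $(h'-h)(y^{\rm SE})\le v<(h'-h)(y^{\rm NW})$, and put
$\psi=\mathbf 1\{h'-h>v\}$. Between any two faces, the increments of $h+\psi$ and $h'-\psi$ lie
between those of $h$ and $h'$, and have the same sum. So both are height functions, and by concavity
the sum of their values is at least that of $h$ and $h'$. As $h'-\psi$ does not cover $y$, its value
is at most that of $h$. Thus $h+\psi$ is optimal, and its increments differ from those of $h$ by at
most one.
\end{proof}

Given integers $\ell,K$, put $s=K\ell$ and $H=(K/60)^2\ell$. Call $z$ \emph{$M$-good} if the
rectangles
\[
z+[0,\ell]\times[0,H],\qquad z+[-s,s]\times[\ell,H],
\]
and their images under the eight symmetries of a square centred at $z$, are all typical, and those
of the second kind have traffic at most $Ms$.

\begin{prop}\label{screen}
For every $M$ there is $K$ such that the following holds for every $\ell$. Let the $z_q$ be
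$M$-good, and let $G$ consist of a staircase block of order $s$ at each of them. Let $B_q$ be an open
$\ell\times\ell$ square with a corner at $z_q$. Let $\omega^0$ be $\omega$ with some of its points in
$\bigcup B_q$ deleted. Let $\Xi\subset\bigcup B_q$ be any configuration having no chain or antichain
of more than $3\ell$ points within one $B_q$.
\begin{itemize}
\item[(i)] If each $z_q$ is the south-west or north-east corner of $B_q$, and each
$\Delta_s^{\{q\}}\ge s/3$, then $F(\omega^0+G+\Xi)=F(\omega^0+G)+|\Xi|$.
\item[(ii)] If each $z_q$ is the north-west or south-east corner of $B_q$, and each
$\Delta_s^{\{q\}}\le2s/3$, then $F(\omega^0+G+\Xi)=F(\omega^0+G)$.
\end{itemize}
\end{prop}

\begin{proof}
Part (ii) is the dual of (i), so we prove (i). Make $G$ out of runs and take $U_0$ from
Lemma~\ref{stable}. An optimal antichain family for $\omega+G$ contains every run that $U_0$ does not
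meet. By Lemma~\ref{twin}(ii), $U_0$ therefore meets at least $s/3-1\ge s/4$ runs at each location.
The runs at one location belong to distinct chains, which we call its \emph{fan}.

We claim that an antichain $\Gamma$ of $\omega+G+\Xi$ with a point $p\in B_q$ misses more than $6\ell$
chains of $U_0$. Suppose not. By symmetry, let $z_q$ be the south-west corner, and take it as origin.
Then $\Gamma$ shares a point with at least $s/4-6\ell\ge s/5$ chains of the fan. Such a point is
comparable with the origin, and is not strictly comparable with $p$. So it lies in one of the
strips $[0,\ell]\times[0,\infty)$ and $[0,\infty)\times[0,\ell]$. We may assume that the vertical
strip contains at least $s/10$ of these points. At most $3\sqrt{\ell H}=s/20$ of them lie below
height $H$. Hence the path of $\Gamma$, and at least $s/20$ paths of the fan, join the short sides
of $\mathcal R=[-s,s]\times[\ell,H]$ while staying along the strip.

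We now count the paths of $U_0$ and $V$ that enter $\mathcal R$.
\begin{itemize}
\item At most $(M+4)s$ of them cross a short side, by Lemma~\ref{stable}.
\item By (d), a chain of $U_0$ that traverses $\mathcal R$ either misses $\Gamma$ or shares with it a
point of $[0,\ell]\times[0,H]$. There are at most $6\ell+s/20\le s$ of these.
\item By (c), $\gap(U_0\cap\omega,V)\le|G|\le2s^2$. So one of the $s/20$ chains of the fan misses at
most $40s$ antichains of $V$. By (d), at most $41s$ paths of $V$ traverse $\mathcal R$.
\end{itemize}
The total is at most $(M+46)s$. Also, at most $2s^2$ points of $\omega$ lie outside $U_0\cup V$. But
$\mathcal R$ has area $2s(H-\ell)\ge cKs^2$. For large $K$ this contradicts (e), and the claim
follows.

Let $V^*$ be optimal for $\omega+G+\Xi$, and suppose that $b$ of its antichains have a point in
$\bigcup B_q$. By (a), in $\omega+G$ we have
\[
\gap(U_0,V^*\setminus\Xi)\le|V^*\cap\Xi|\le6\ell b .
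\]
By the claim and \eqref{gap}, this forces $b=0$. So, by (b), deleting any set of points of
$\omega+G+\Xi$ in $\bigcup B_q$ lowers $F$ by the size of that set.
\end{proof}

\section{Locally Poissonian Configurations}

From now on $F$ has an angle $\phi\in(0,\pi)$, and ``with high probability'' refers to
$n\to\infty$. For each configuration we fix an optimal pair in a measurable way. We write $D_x$ for
the change of a functional when $x$ is added.

We use the Mecke formula, the Poincar\'e inequality, the Wiener--It\^o expansion and Mehler's
formula for Poisson processes \cite{LP}. If a functional $Z$ of a Poisson process of total mass
$A\ge1$ has $|D_xZ|\le C$, then by \cite{Wu}
\begin{equation}\label{conc}
\Pr(|Z-\E Z|>u)\le2e^{-cu^2/(A+u)} .
\end{equation}
In particular $\E(Z-\E Z)^4=O(A^2)$.

\subsection{Regular configurations}

Divide $\mathcal S$ into square \emph{cells} $Q$ of side $R$, where $R\to\infty$ and
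$R\le n^{1/20}$. A random configuration $\omega$ is \emph{regular} if $\E|\omega|=n+o(n)$ and the
total variation distance between $\omega\cap Q$ and $\Pi\cap Q$, averaged over the cells, tends to
zero.

\begin{lemma}\label{transplant}
Let $\omega,\omega'$ be regular and coupled in any way, and let $U$ be a family of $O(\sqrt n)$
chains in $\omega$. There is a family $\tilde U$ of as many chains in $\omega'$, which has the same
points as $U$ in every cell where $\omega$ and $\omega'$ coincide, and which satisfies
\[
\sum_Q\big(|U\cap Q|-|\tilde U\cap Q|\big)_+=o(n)\quad\text{in probability}.
\]
The same holds for antichains.
\end{lemma}

\begin{proof}
Consider a list of at most $R^{3/2}$ rectangles in $Q$ with corners in $R^{-5}\mathbb Z^2$. Let
$\Psi$ be the largest size of a union of chains, one in each rectangle. There are
$\exp O(R^{3/2}\log R)$ lists. By \eqref{conc}, with probability tending to one $\Pi\cap Q$ has the
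following properties: $|\Psi-\E\Psi|\le R^{1.9}$ for every list; the number of points is within
$R^{1.9}$ of $R^2$; and no two points have a coordinate within $R^{-4}$ of each other. By
regularity, both $\omega$ and $\omega'$ have these properties in all but a vanishing fraction of
the cells.

Each chain visits at most $2\sqrt n/R$ cells. So all but a vanishing fraction of the cells are
visited by at most $R^{3/2}$ chains. The cells that are exceptional in either sense contain $o(n)$
points of $\omega$, because the other cells already contain $n-o(n)$.

Leave $U$ unchanged where the configurations coincide, and delete its points in the remaining
exceptional cells. In any other cell, assign to each chain the largest lattice rectangle lying
strictly between its first and last points there. This rectangle contains all its other points in
the cell. Replace these pieces by chains of $\omega'$ attaining $\Psi$. The loss is at most
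$2R^{3/2}+2R^{1.9}=o(R^2)$ per cell.
\end{proof}

Applying the lemma to $\omega$ and $\Pi$, in both directions, shows that $L^{(k)}$ has the same
first order asymptotics in both. The same is true of the sums of columns. Since $L^{(k)}$ is concave
in $k$, a regular configuration has the usual limit shape. The numbers of chains and antichains in
its optimal pair therefore satisfy
\begin{equation}\label{kj}
(k,j)/\sqrt n\to(\kappa(\phi),\iota(\phi))\quad\text{in probability}.
\end{equation}

Next let $U$ be optimal for $(F,\omega)$, and $V'$ optimal for $(F',\omega')$, where $F$ and $F'$
have the same angle. Then $\gap(\tilde U,V')=o(n)$ for $(F',\omega')$, after discarding
$o(\sqrt n)$ of the shortest chains if necessary. So \eqref{gap} gives:
\begin{equation}\label{cover}
\text{all but $o(n)$ of the points in cells where $\omega,\omega'$ coincide lie in $U\cup V'$.}
\end{equation}

Finally, let $z$ be uniform in $\mathcal S$. Each path crosses each horizontal or vertical line once.
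So, on the event $k+j\le C\sqrt n$, the mean traffic of a rectangle placed at $z$ is at most $C$
times its width. A rectangle of large area is typical for $\Pi$ with probability close to one.
Hence, for regular $\omega$ and any large $K$,
\begin{equation}\label{tame}
\lim_{W\to\infty}\limsup_n\Pr(z\text{ is not tame})=0,\qquad
\limsup_{\ell\to\infty}\limsup_n\Pr(z\text{ is not $M$-good})\le C/M .
\end{equation}

\subsection{The sides of the square}

The next lemma is related to the asymptotic determinism of insertion, due to Romik and \'Sniady
\cite{RS}. We need a version that holds for every regular configuration.

\begin{lemma}\label{sides}
After passing to a subsequence, there is $x_0\in[0,1]$ with the following property. For each
$\gamma>0$ and all small enough $\eta>0$, the optimal pair $(U,V)$ of any regular configuration
satisfies, in probability,
\[
\big|V\cap\sqrt n\,([0,x_0-\gamma]\times[0,\eta])\big|=o(n),\qquad
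\big|U\cap\sqrt n\,([x_0+\gamma,1]\times[0,\eta])\big|=o(n).
\]
The same holds with the two coordinates exchanged.
\end{lemma}

\begin{proof}
By \eqref{kj} we may measure the values of families using a functional $A_a$ of angle $\phi$. Let
$x_n$ be the probability that $A_a(\Pi)$ increases when one point with uniform abscissa is added
below the square. Pass to a subsequence along which $x_n\to x_0$.

Now add below the square an antichain $\Sigma$, whose abscissae form a Poisson process of intensity
$\beta\le1/2$. By the Pieri rule, the diagram of $\Pi+\Sigma$ follows the Schur measure whose two
specializations have generating functions $e^{\sqrt n z}(1+\beta z)$ and $e^{\sqrt n z}$. By
\cite{Ok}, the probability that $x\in\{\lambda_i-i\}$ is $\sum_{q>x}\alpha_q\alpha'_q$, where
\[
\sum_q\alpha_qz^q=e^{\sqrt n(z-1/z)}(1+\beta z)=\Big(\sum_q\alpha'_qz^{-q}\Big)^{-1}.
\]
With $J_q=J_q(2\sqrt n)$ the Bessel function, this means that $\alpha_q=J_q+\beta J_{q-1}$ and
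$\alpha'_q=\sum_{i\ge0}(-\beta)^iJ_{q+i}$. Since $\alpha'_q+\beta\alpha'_{q+1}=J_q$, the probability
exceeds its value at $\beta=0$ by $\beta J_x\alpha'_{x+1}$. Up to a constant, $A_a$ equals
$\sum_i(\lambda_i-i-a)_+$. Using $\sum J_x^2=1$, $\sum x^2J_x^2=2n$ and the Cauchy--Schwarz
inequality, we get
\[
\E[A_a(\Pi+\Sigma)-A_a(\Pi)]=\beta\sum_x(x-a)_+J_x\alpha'_{x+1}
=\beta\sqrt n\,\big(x_n+O(\beta)\big),
\]
uniformly in $n$. The linear term is identified by differentiating at $\beta=0$.

Put $b=x_0-\gamma$, which we may assume positive, and fix a small $\beta$. An optimal chain family for
$\Pi+\Sigma$ contains at least $A_a(\Pi+\Sigma)-A_a(\Pi)$ points of $\Sigma$. On average only
$\beta b\sqrt n$ points of $\Sigma$ have abscissa below $b\sqrt n$. So, with probability bounded
away from zero, the family has at least $c\sqrt n$ chains that begin at a point of $\Sigma$ to the
right of $b\sqrt n$.

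Let $U^*$ have the greatest value among families in $\Pi$ with at least $c\sqrt n$ chains entirely to
the right of $b\sqrt n$. We have shown that $A_a(\Pi)-\val U^*=O(\sqrt n)$ with probability bounded
away from zero. By \eqref{conc}, this difference is $o(n)$ in probability.

Use Lemma~\ref{transplant} to move $V$ to a family $\tilde V$ in $\Pi$. Then
$\gap(U^*,\tilde V)=o(n)$. An antichain with a point in $\sqrt n\,([0,b]\times[0,\eta])$ can meet the
above chains only in the bottom strip of height $\eta\sqrt n$. With high probability it has at most
$3\sqrt{\eta n}$ points there. For small $\eta$ it therefore misses at least $c\sqrt n/2$ chains.
By \eqref{gap} there are only $o(\sqrt n)$ such antichains, and each has $O(\sqrt n)$ points. This
proves the first estimate for $\tilde V$, and hence for $V$.

The second estimate is the dual one, since reflection in a vertical line replaces $x_n$ by $1-x_n$.
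Reflection in the diagonal exchanges the coordinates.
\end{proof}

Put $\chi(y)=1$ if $y$ lies in the first rectangle of the lemma or in its image under exchange of
coordinates. Put $\chi(y)=0$ for the second rectangle and its image. A point $y$ of the
configuration is \emph{inert} if $\chi(y)=1$ and $y\notin V$, or if $\chi(y)=0$ and $y\notin U$. By
(b), deleting inert points preserves optimality and lowers $F$ by the sum of their $\chi$-values.

\subsection{Comparison of two configurations}

Let $\mathcal D$ be a union of cells. Let $\zeta$ be a Poisson process on $\mathcal D$ of constant
intensity $\epsilon\le1$, bounded away from zero. A \emph{system} is a regular configuration
$\omega$ made up of a configuration $\xi$ independent of $\zeta$, the points of $\zeta$, and their
\emph{companions}. There are three kinds.
\begin{itemize}
\item In a \emph{plain} system there are no companions.
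\item In an \emph{anchored} system each point of $\zeta$ has two companions, determined by its
position and by an independent mark. They lie outside $\mathcal D$, in the rectangles of
Lemma~\ref{sides}. Thus all but $o(n)$ of them are inert.
\item In a \emph{mirrored} system $\mathcal D$ lies above the diagonal, and the companion of a point
is its reflection in the diagonal.
\end{itemize}
Put $r=2$ for a mirrored system and $r=1$ otherwise. Let $\tilde F=F(\omega)$, except that in an
anchored system we subtract the sum of $\chi$ over all companions.

Let $\omega'$ be a plain system made from $\xi'$ and the same $\zeta$, with $(\xi,\xi')$ independent
of $\zeta$. A cell $Q\subset\mathcal D$ is \emph{shared} if $\xi$ and $\xi'$ coincide on it. In the
mirrored case we also require that $\xi$ be symmetric on the union of $Q$ and its reflection. For a
box $B$, the \emph{exterior} of $B$ consists of $\xi$, $\xi'$ and the marked points of $\zeta$
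outside $B$. Let $\Var_B$ denote variance conditional on the exterior. With $B_z=z+[0,\ell]^2$, define
\[
\|Z\|_\ell^2=\frac1{n\ell^2}\int\E\big[\mathbf 1\{B_z\text{ lies in a shared cell}\}
\Var_{B_z}Z\big]\,dz .
\]
In what follows $\ell$ runs through the powers of two.

\begin{prop}\label{compare}
Let $F$ and $F'$ have the same angle, and put $Z=\tilde F-rF'(\omega')$. Then
\[
\lim_{\ell\to\infty}\limsup_n\|Z\|_\ell=0 .
\]
\end{prop}

\begin{proof}
Let $z$ be uniform in $\mathcal S$, put $B=B_z$, and include $z$ in the exterior. We work on the event
that $B$ lies in a shared cell. Since $R\to\infty$, any fixed neighbourhood of $B$ then lies in the
same cell, except with probability $o(1)$.

Let $\omega_B=\omega$, except that in the anchored case we delete the companions of $\zeta\cap B$.
With high probability these are inert. In that case $\omega_B$ inherits the optimal pair of $\omega$,
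and $\tilde F-F(\omega_B)$ equals a function of the exterior.

\medskip\noindent\emph{Step 1: the effects of staircases agree.}
Let $z^*$ be a location outside $B$ at a fixed displacement from $z$. Define $g_t$ and $\Delta_t^S$
for $(F,\omega_B)$, using the location $z^*$ and, in the mirrored case, also its reflection. Define
$g_t'$ and $\Delta_t'$ for $(F',\omega')$, using $z^*$ alone. We claim that for each fixed $t$, with
high probability,
\begin{equation}\label{agree}
\big|\Delta_t^S-|S|\Delta_t'\big|\le|S|\quad\text{for every set $S$ of these locations}.
\end{equation}

Choose $W$ large. By \eqref{tame} the locations are tame, in both configurations, except with a small
probability. Let $G$ be a uniformly random configuration in $z^*+[-\delta,\delta]^2$ consisting of
runs of lengths $1,\dots,t$. Add $G$ to $\zeta$, with independent marks. By the Mecke formula, the
new law of $\zeta$ has a density with respect to the old one whose $L^2$ norm is bounded uniformly
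in $n$. So events of probability $o(1)$ remain so.

Consequently, after $G$ has been added, the following statements hold with high probability. In the
anchored case the companions of $G$ and of $\zeta\cap B$ are inert, and we delete them. By
\eqref{cover}, the optimal pairs $(U,V)$ and $(U',V')$ of the two enlarged configurations satisfy
$G\subset U\cup V'$ and $G\subset U'\cup V$. In the mirrored case the same is true at the second
location, with $(U',V')$ and $G$ replaced by their reflections. To see this, apply \eqref{cover} to
$\omega$ and the reflection of $\omega'$.

Suppose that $U$ meets $a_q$ runs at location $q$. Then $V'$, or its reflection, contains the other
runs. Lemma~\ref{twin} gives $\Delta_t'\le a_q+1$ and $\Delta_t^S\ge\sum_Sa_q$, so that
$\Delta_t^S\ge|S|(\Delta_t'-1)$. Similarly, if $U'$ meets $a'$ runs, then
$\Delta_t^S\le|S|(a'+1)\le|S|(\Delta_t'+1)$. The event \eqref{agree} does not depend on $W$, so
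letting $W\to\infty$ proves the claim. Summing over $t<s$ gives, for fixed $s$ and with high
probability,
\begin{equation}\label{gain}
|g_s-rg_s'|\le2s .
\end{equation}

\medskip\noindent\emph{Step 2: $Z$ depends on $B$ only up to $O(\ell)$.}
We show that for every $\alpha>0$ there is $K'$ with the following property. For all large $\ell$
there are an event $\mathcal E$ and a variable $Z_0$, both determined by the exterior, such that
\begin{equation}\label{bounded}
\limsup_n\Pr(B\text{ is in a shared cell},\ \mathcal E^c)\le\alpha,\qquad
\lim_{\ell\to\infty}\limsup_n\Pr(\mathcal E,\ |Z-Z_0|>K'\ell)=0 .
\end{equation}

Take a large integer $\nu$ and put $\ell'=(\nu+2)\ell$. We shall apply Proposition~\ref{screen} at
scale $\ell'$, with $s=K\ell'$. For $1\le i\le\nu$, call $z+(-\ell,-i\ell)$ a \emph{lower} candidate
and $z+(-\ell,(i+1)\ell)$ an \emph{upper} candidate. Then $B$ lies in the $\ell'$-square to the
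north-east of each lower candidate, and in that to the south-east of each upper candidate.

A location is \emph{high} if $\Delta_s'\ge s/2$ there, and \emph{low} otherwise. Call $B$ \emph{bad} if
all its lower candidates are low and all its upper candidates are high. If $B$ is bad, then its
translates upwards by $3\ell,4\ell,\dots,(\nu+2)\ell$ are not. So $B$ is bad with probability at most
$3/\nu+o(1)$. Choose $\nu$, and then $M$, so large that the following has probability at least
$1-\alpha$ for large $\ell$: the box $B$ is not bad, and all candidates (and their reflections, if
$r=2$) are $M$-good in both configurations. This is possible by \eqref{tame}. Take $K$ from
Proposition~\ref{screen}.

Let $\omega^0$ and $\omega'^0$ be the two configurations with $\zeta\cap B$ and its companions removed.
Let $\mathcal E$ be the event that $B$ is in a shared cell and that, for some candidate $z^*$, the
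same one of the two conclusions of Proposition~\ref{screen} holds for $(F,\omega^0)$ and
$(F',\omega'^0)$, for all admissible $\Xi$ in $B$ and, for $\omega^0$ when $r=2$, its reflection. This
event is determined by the exterior. If $B$ is not bad, it has a high lower candidate or a low upper
candidate. By \eqref{agree} with $t=s$, and Proposition~\ref{screen}, the first part of
\eqref{bounded} follows.

The set $\zeta\cap B$ is admissible with probability tending to one as $\ell\to\infty$. When it is,
and $\mathcal E$ occurs, the terms proportional to $|\zeta\cap B|$ cancel in
\[
\big(F(\omega_B)+g_s\big)-r\big(F'(\omega')+g_s'\big).
\]
This quantity then equals a function of the exterior. As \eqref{gain} holds with high probability for
all the candidates at once, we obtain the second part of \eqref{bounded}, with $K'=2K(\nu+2)$.

\medskip\noindent\emph{Step 3: the Aizenman--Wehr argument.}
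Let $\ell=m\ell_0$, and split $B$ into $m^2$ boxes $b$ of side $\ell_0$. Conditionally on the exterior
of $B$, write the Hoeffding decomposition of $Z$ in the contents of these boxes as
\[
Z=\text{constant}+\sum_bZ_b+Z_{\rm rem}.
\]
Here the $Z_b$ are independent and centred, and $Z_{\rm rem}$ collects the terms that involve two or
more boxes. A term involving $i$ boxes contributes once to $\Var_BZ$, and $i$ times to the
conditional mean of $\sum_b\Var_bZ$. Therefore
\begin{equation}\label{rem}
\ell^{-2}\,\E\big[Z_{\rm rem}^2;\ B\text{ is in a shared cell}\big]
\le\|Z\|_{\ell_0}^2-\|Z\|_\ell^2+o(1).
\end{equation}

Suppose that the proposition fails. By \eqref{rem} and a diagonal argument, there is a subsequence
along which $\|Z\|_\ell^2$ converges for each $\ell$, to limits that decrease to some $w>0$. For large
$\ell_0$ the right side of \eqref{rem} is then as small as we please, uniformly in $m$.

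Adding a point to $\zeta$ changes $Z$ by a bounded amount. Hence
$\Sigma:=\ell^{-2}\sum_b\Var_BZ_b$ is at most a constant $C_0$, and $|Z_b|$ has conditional third
moment $O(\ell_0^3)$. For large $\ell_0$, with probability at least $w/4C_0$, the box $B$ is in a
shared cell and $\Sigma\ge w/4$. Take $\alpha=w/8C_0$ in Step 2.

Given such an exterior, the Berry--Esseen theorem shows that $\ell^{-1}\sum_bZ_b$ is within $O(1/m)$
of a normal law of variance at least $w/4$. So for large $m$ it lies outside any given interval of
length $2K'+2$ with probability at least some $p>0$, where $p$ depends only on $K'$ and $w$. Choose
$\ell_0$ so large that $\Pr(\mathcal E,\ |Z_{\rm rem}|>\ell)<\alpha p/4$. Then
$\Pr(\mathcal E,\ |Z-Z_0|>K'\ell)\ge\alpha p/2$ for all large $m$, and for $n$ large depending on $m$.
This contradicts \eqref{bounded}.
\end{proof}

\subsection{A local approximation}

Define
\[
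X_Q(\Xi)=\E F\big(\Xi+(\Pi\setminus Q)\big)-\E F(\Pi),\qquad X(\omega)=\sum_QX_Q(\omega\cap Q),
\]
where $\Xi\subset Q$ and the sum is over the cells off the diagonal. Then $0\le D_xX\le1$, and $X$ is
invariant under reflection in the diagonal.

For each translate of the grid of $\ell$-boxes, the Efron--Stein inequality bounds the variance over
$\zeta$ by the sum of the conditional variances over the boxes. Averaging over translates gives
\begin{equation}\label{block}
\E\Var(Z\mid\xi,\xi')\le\ell^{-2}\int\E\Var_{B_z}Z\,dz .
\end{equation}
For the functionals considered here $\Var_{B_z}Z\le C\ell^2$ always. So boxes that meet a cell
boundary, or lie in a vanishing fraction of the cells, contribute $o(n)$.

\begin{prop}\label{poisson}
For the plain system $\zeta=\Pi$, with every cell counted as shared,
\[
\lim_{\ell\to\infty}\limsup_n\|F-X\|_\ell=0 .
\]
Consequently $\Var(F(\Pi)-X(\Pi))=o(n)$. Moreover $\Var(F(\Pi)-F'(\Pi))=o(n)$ whenever $F'$ has the
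same angle as $F$.
\end{prop}

\begin{proof}
Keep each cell of $\Pi$ with probability $1/2$, and resample the other cells to obtain $\Pi'$.
Proposition~\ref{compare} applies to $F(\Pi)-F(\Pi')$, with $\mathcal D$ the union of the kept cells.
It holds for every sequence of sets $\mathcal D$, and so on average over their choice.

Let $B\subset Q$, with $Q$ kept and off the diagonal. Decompose $F(\Pi)=\sum_IF_I$ according to the set
$I$ of cells other than $Q$ on which a Hoeffding term depends. Then $F_\emptyset=X_Q$ plus a constant,
and
\[
\E\Var_B\big(F(\Pi)-F(\Pi')\big)=2\sum_I(1-2^{-|I|})\,\E\Var_BF_I\ \ge\ \E\Var_B(F-X).
\]
This proves the first assertion. The second follows from \eqref{block}. The third follows from
\eqref{block} and Proposition~\ref{compare} with $\omega=\omega'=\Pi$.
\end{proof}

\section{Asymptotic Fluctuations in a Conjugacy Class}

Fix $\tau$ in the given class, and let $u_1,\dots,u_N$ be independent and uniform on $[0,\sqrt n]$.
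The configuration
\[
\omega_*=\{(u_i,u_{\tau(i)}):1\le i\le N\}
\]
represents a uniform element of the class \cite{Du}, since its permutation is $\tau$ conjugated by
the ranking of the $u_i$. If $\theta=1$, we let $R$ grow so slowly that $R^2(n-2m_2)=o(n)$.

Suppose we are told which grid interval contains each $u_i$. The points in a cell off the diagonal
involve disjoint pairs of variables, so they are then independent and uniform in the cell. Their
number is a sum of indicators, each dependent on boundedly many others, and has mean $R^2$. By the
Chen--Stein bound \cite{AGG} it is Poisson up to an error $O(R^4/n)$. Thus $\omega_*$ is regular.

\subsection{Reduction to the local approximation}

\begin{prop}\label{class}
We have $\Var\big(F(\omega_*)-X(\omega_*)\big)=o(n)$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Fix small $\rho,\gamma>0$, and
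take $x_0$ and a small $\eta\le\gamma$ from Lemma~\ref{sides}. The endpoints of all intervals below
are rounded to the grid. Write $\mathcal R=F-X$.

\medskip\noindent\emph{Step 1: construction of a system.}
Suppose first that $\theta<1$. Let $\mathcal J$ be $[\eta\sqrt n,\sqrt n]$ with the interval
$\sqrt n\,[x_0-\gamma,x_0+\gamma]$ removed, and let $\mathcal D=\mathcal J^2$. A positive proportion
of the symbols lie in 3-cycles, or else a positive proportion lie in longer cycles. Within cycles of
the one kind, choose $\lfloor\rho n\rfloor$ disjoint \emph{slots}. Labelling symbols consecutively
along a cycle, a slot is a set $\{i-2,\dots,i+3\}$, whose elements need not be distinct.

The slot is \emph{active} if $u_i,u_{i+1}\in\mathcal J$ and all its other variables are below
$\eta\sqrt n$. Its \emph{main point} is then $(u_i,u_{i+1})$, and the companions of that point are
$(u_{i-1},u_i)$ and $(u_{i+1},u_{i+2})$.

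In a cycle of length at least four, an active slot also has the points $(u_{i-2},u_{i-1})$ and
$(u_{i+2},u_{i+3})$, which may coincide. They lie in the corner $[0,\eta\sqrt n]^2$. Replace them by
independent uniform points of this corner. The configuration remains regular, by the argument given
for $\omega_*$.

With high probability this replacement does not change $F$. Indeed, an antichain through the corner
lies in the two side strips of width $\eta\sqrt n$. Apart from the fixed points, which contribute at
most one point to an antichain, and the new points, the configuration splits into three sets of
independent uniform points. A first moment bound thus shows that the antichain has at most
$C\sqrt{\eta n}$ points. But every antichain of an optimal pair meets all $k\ge c\sqrt n$ chains. So
for small $\eta$ the family $V$ avoids the corner, both before and after the replacement, and (b)
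applies. By the Efron--Stein inequality, the change in $X$ has variance at most $C\eta n$.

If $\theta=1$, let $\mathcal D$ be the union of the cells above the diagonal, and let the slots be
$\lfloor\rho n\rfloor$ of the 2-cycles. A slot is active if one of its points lies in $\mathcal D$.
That is its main point, and the other is its companion.

In both cases let $\xi$ consist of all points other than the main points and their companions. Given
$\xi$, the main points with their companions are independent and identically distributed, and the main
points are uniform in $\mathcal D$. Replace their number by an independent Poisson variable with the
same mean, by deleting some or adding independent copies. This affects $O(\sqrt{\rho n})$ points in
the $L^2$ sense, and preserves regularity. The result is a system $\omega$, which is anchored if
$\theta<1$ and mirrored if $\theta=1$. By the Poincar\'e inequality,
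\begin{equation}\label{small}
\Var(\mathcal R(\omega)\mid\xi)\le C\rho n .
\end{equation}

\medskip\noindent\emph{Step 2: a sharper conditional variance.}
Let $\tilde{\mathcal R}=\tilde F-X$, where in the anchored case $X$ is evaluated without the
companions. We claim that
\begin{equation}\label{quenched}
\E\Var(\tilde{\mathcal R}\mid\xi)=o(n).
\end{equation}

Let $I\times J\subset\mathcal D$ be a macroscopic rectangle, with $I$ and $J$ disjoint. Given their
number, the points of $\xi$ in it are independent and uniform. That number is
$(1-\epsilon)|I||J|+O(\sqrt n)$ in probability. So we can couple $\xi$ with a Poisson process $\xi'$
of intensity $1-\epsilon\mathbf 1_{\mathcal D}$, independent of $\zeta$, in such a way that they differ
by $O(\sqrt n)$ points in $I\times J$. All but a vanishing fraction of the cells in $I\times J$ are then
shared. In the mirrored case this uses our choice of $R$. The configuration $\omega'=\xi'+\zeta$ has
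the law of $\Pi$.

For a box $B$ in a shared cell $Q$, up to terms determined by the exterior of $B$,
\[
\tilde{\mathcal R}=\big[\tilde F-rF(\omega')\big]+r\big[F(\omega')-X_Q(\omega'\cap Q)\big].
\]
Proposition~\ref{compare} controls the first bracket. Proposition~\ref{poisson} controls the second,
because conditioning also on $\xi'\cap B$ can only lower the mean conditional variance. Finitely many
such rectangles cover all but an arbitrarily small proportion of $\mathcal D$. Thus \eqref{block}
gives \eqref{quenched}.

Let $f_1(x)$ and $f_2(x,y)$ be the conditional means, given $\xi$, of the first and second differences
of $\tilde{\mathcal R}$ when points are added to $\zeta$ with independent marks. By \eqref{quenched} and
the Wiener--It\^o expansion,
\begin{equation}\label{kernels}
\E\int_{\mathcal D}f_1^2=o(n),\qquad \E\int_{\mathcal D^2}f_2^2=o(n).
\end{equation}

\medskip\noindent\emph{Step 3: the dependence on $\xi$.}
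Put $\bar{\mathcal R}(\xi)=\E[\mathcal R(\omega)\mid\xi]$. We apply the Efron--Stein inequality to
$\bar{\mathcal R}$, resampling either a whole slot or a variable outside the slots. Each resampling
moves boundedly many points. The slots contribute at most $C\rho n$, and the fixed points contribute
$o(n)$.

In the mirrored case, cycles longer than two also contribute $o(n)$, and we resample each remaining
2-cycle as a whole. Adding a new 2-cycle with a point $x\in\mathcal D$ changes $\bar{\mathcal R}$ by
$f_1(x)$, which tends to zero in probability. By exchangeability, so does the effect of then removing
the old one. Hence $\Var\bar{\mathcal R}\le C\rho n+o(n)$.

In the anchored case, let $i$ be uniform among the remaining symbols. Resampling $u_i$ as $u'$ adds
the points
\[
x'=(u_{\tau^{-1}(i)},u'),\qquad y'=(u',u_{\tau(i)}),
\]
and then removes two old points. Ties between coordinates in the intermediate configuration are broken
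at random. By exchangeability it is enough to estimate the effect of the addition. Both new points lie
in $\mathcal D$ except with probability $O(\gamma)$. We show that on this event
\begin{equation}\label{increment}
\bar{\mathcal R}(\xi+x'+y')-\bar{\mathcal R}(\xi)\to0\quad\text{in probability}.
\end{equation}

Move $x'$ and $y'$ by independent uniform vectors in $[-\delta,\delta]^2$, and call the results $x$ and
$y$. With high probability, every interval of length $2\delta$ contains at most $4\delta\sqrt n$ of the
$u_i$. Given $\xi$, the density $p(x,y)$ of the pair is then at most $C/(n\delta^2)$, and its two
marginal densities are at most $C/n$. In particular
\begin{equation}\label{density}
\int p^2\le C/(n\delta^2).
\end{equation}
By the marginal bounds and \eqref{tame}, both $x$ and $y$ are tame with probability close to one when
$W$ is large. By Lemma~\ref{blur}, the move then leaves $F$ unchanged. It also changes $X$ by little
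in mean. For this, apply the same lemma to the configuration $(\omega\cap Q)+(\Pi\setminus Q)$ that
defines $X_Q$, which by regularity is close in law to $\Pi$ for most $Q$. So we may prove
\eqref{increment} with $x,y$ in place of $x',y'$, for fixed $W$.

Now add $x$ and $y$ to $\zeta$, with independent marks. Their companions are inert with high
probability. Indeed, by the Mecke formula, the probability that $x$ has a companion that is not inert is
\[
\epsilon^{-2}\,\E\sum_{x\in\zeta}\mathbf 1\{x\text{ has such a companion}\}
\sum_{y\in\zeta\setminus\{x\}}p(x,y).
\]
By the Cauchy--Schwarz inequality, \eqref{density} and the marginal bounds, this is
$o(\sqrt n)\,O(n^{-1/2})$. The same applies to $y$. Also, companions do not affect the increments of
$X$ in $\mathcal D$. Consequently
\[
\bar{\mathcal R}(\xi+x+y)-\bar{\mathcal R}(\xi)=f_1(x)+f_1(y)+f_2(x,y)+o(1)
\]
in probability. The first two terms tend to zero by \eqref{kernels} and the marginal bounds. For the
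third, \eqref{kernels} and \eqref{density} give $\int p\,|f_2|\le\|p\|_2\|f_2\|_2\to0$. This proves
\eqref{increment}. Since the increments are bounded, we conclude that
\[
\Var\bar{\mathcal R}\le C(\rho+\gamma)n+o(n).
\]

\medskip\noindent\emph{Step 4: conclusion.}
Combine the last bound with \eqref{small} and the estimates of Step 1. Off an event of probability
$o(1)$, the variable $\mathcal R(\omega_*)$ differs from a constant by a variable of mean square at most
$C(\rho+\gamma)n+o(n)$. Here $C$ does not depend on $\rho$ or $\gamma$. As $\mathcal R(\omega_*)$ is a
function of the $u_i$ with bounded differences, its centred fourth moment is $O(n^2)$. Letting
$\rho,\gamma\to0$ completes the proof.
\end{proof}

\subsection{The limit $n\to\infty$ for local sums}

Let $\Pi^\theta$ be obtained from $\Pi$ by keeping each point with probability $\theta$ and adding an
independent Poisson process of intensity $1-\theta$. Put $\theta_n=2m_2/n$.

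\begin{prop}\label{clt}
Let $Y=\sum_QY_Q(\omega\cap Q)$, summed over the cells off the diagonal, be invariant under reflection
in the diagonal, with $|D_xY|\le C$. Suppose that the average of $\E D_xY(\Pi)$ along any horizontal or
vertical line tends to zero, uniformly in the line. Then $(Y(\omega_*)-\E Y(\omega_*))/\sqrt n$ is
asymptotically normal, in the sense of Theorem~\ref{main}, with variance
\[
n^{-1}\big[\Var Y(\Pi)+\Cov\big(Y(\Pi),Y(\Pi^{\theta_n})\big)\big].
\]
For $n+O(\sqrt n)$ independent uniform points, the same holds with variance $n^{-1}\Var Y(\Pi)$.
\end{prop}

\begin{proof}
We use Lindeberg's method. Each variable in a cycle of length at least three occurs in two points. One
variable at a time, replace its two occurrences by independent copies. Consider the step at which
$(a,b),(b,c)$ become $(a,b),(b',c)$. Remove the points, at most four, that involve $a$, $b$ or $c$, and
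call the rest $\omega^-$. Except with probability $O(R^2/n)$, no two of the removed points lie in the
same cell off the diagonal, before or after the step. In that case $Y$ equals $Y(\omega^-)$ plus the
sum of $D_xY(\omega^-)$ over the removed points.

Let $\varphi$ have three bounded derivatives, and let $y_0$ be a constant. Expand
$\varphi((Y-y_0)/\sqrt n)$ to second order about $Y(\omega^-)$, and condition on all variables except
$a,b,b',c$. The step does not alter the law of any one point. It alters the law of only one pair of
points, namely the displayed one. So the expectation changes by at most
\[
\frac Cn\,\E\big[\mathsf r(b)^2+\mathsf c(b)^2\big]+O(R^2n^{-3/2}),
\]
where $\mathsf r(b)$ and $\mathsf c(b)$ are the averages of $D_xY(\omega^-)$ along the horizontal and
vertical lines with coordinate $b$.

The cells of $\omega^-$ off the diagonal are Poisson up to an error $O(R^4/n)$. So, for fixed $b$, these
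averages have mean $o(1)$. Resampling one variable changes them by $O(R/\sqrt n)$, and changes them at
all only with probability $O(R/\sqrt n)$. Their variances are thus $O(R^3/\sqrt n)=o(1)$. The total
error over all the steps is therefore $o(1)$.

Fixed points do not enter $Y$. We are left with $n-2m_2$ independent points and $m_2$ independent
symmetric pairs. Replace these two numbers by independent Poisson variables with the same means, which
adds or removes $O(\sqrt n)$ points. By the estimate just made, the conditional mean increment of $Y$
at each addition is $o(1)$ in $L^1$. The martingale part of the total change is $O(n^{1/4})$. So $Y$
changes by $o(\sqrt n)$ in $L^1$. This step alone deals with the case of independent points.

In the Poissonized model, distinct pairs consisting of a cell and its reflection are independent. Each
pair contributes a term with centred fourth moment $O(R^4)$, so Lyapunov's theorem applies. The
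configuration in $Q$, and the reflection of that in the opposite cell, have the joint law of $\Pi\cap Q$
and $\Pi^{\theta_n}\cap Q$. This gives the stated variance. Finally, take $y_0$ to be the mean of $Y$
in this model. Since $\Var Y(\omega_*)=O(n)$, we may replace $y_0$ by $\E Y(\omega_*)$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{maincor}}

Summation by parts gives
\begin{equation}\label{parts}
T_f=f(-\infty)\,|\omega|+\sum_{a\in\mathbb Z}
\Big[f\Big(\frac{a+1}{\sqrt N}\Big)-f\Big(\frac a{\sqrt N}\Big)\Big]A_a .
\end{equation}
The coefficients of the $A_a$ have bounded total mass, and each $A_a$ has variance $O(n)$.

If $a/\sqrt n\to x\ge2$, the limit shape shows that the optimal family for $A_a$ has $\E|U|=o(n)$.
Moving or deleting a point can lower $A_a$ only if the point is in $U$. So the Efron--Stein and
Poincar\'e inequalities give $\Var A_a=o(n)$, both for $\omega_*$ and for $\Pi$. Dually, $|\omega|-A_a$
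has variance $o(n)$ if $x\le-2$. For such $a$ we take $X$ to be zero, or the number of points in cells
off the diagonal, respectively. We use the latter also for the term $|\omega|$ in \eqref{parts}.

Let $X^T$ be the linear combination of the functionals $X$ that corresponds to $T$.
Propositions~\ref{poisson} and~\ref{class}, with dominated convergence in \eqref{parts}, give
\begin{equation}\label{approx}
\Var(T-X^T)=o(n)\quad\text{for both $\Pi$ and $\omega_*$}.
\end{equation}

Let $\bar d$ be the average of $d(x)=\E D_xT(\Pi)$ over $\mathcal S$. Adding a point with a given
ordinate and a uniform abscissa to a set of independent uniform points produces a uniform permutation.
Hence $d$ has average $\bar d$ along every horizontal line, and likewise along every vertical line. The
same is true for each $A_a$ separately, and $\E D_xX(\Pi)=\E D_xF(\Pi)$ in the cells off the diagonal. It
follows that
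\[
Y=X^T-\bar d\cdot\#\{\text{points in cells off the diagonal}\}
\]
satisfies the hypotheses of Proposition~\ref{clt}. The subtracted term has variance $o(n)$ for
$\omega_*$. For $\Pi$, the variable $Y$ differs from $T-\bar d\,|\Pi|$ by a variable of variance $o(n)$,
and $\bar d(|\Pi|-n)$ is the projection in the definition of the $w_d$. By Mehler's formula, the variance
in Proposition~\ref{clt} is therefore
\[
\sum_{d\ge1}(1+\theta_n^d)\,w_d+o(1).
\]
Since $D_xT$ is bounded, $\sum_dd\,w_d\le C$, and we may replace $\theta_n$ by $\theta$. Together with
\eqref{approx}, this proves the asymptotic normality. The convergence of $\Var T/N-v_N$ follows from
the bound on fourth moments.

It remains to show that $\sum_dw_d\to\sigma^2(f)$. First let $T=T_f$, with $f$ a polynomial on $[-3,3]$.
Conditioning \eqref{approx} on $|\Pi|$, we find integers $N'=n+O(\sqrt n)$ such that
$\Var(T-X^T)=o(n)$ for $N'$ independent uniform points. By Proposition~\ref{clt}, $T/\sqrt n$ for these
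points is, after centring, asymptotically normal with variance $\sum_dw_d$. These points represent a
uniform permutation. With high probability its diagram has no row or column longer than $3\sqrt N$. By
\eqref{parts}, replacing $N$ by $N'$ in $T_f$ changes it by a variable of variance $o(n)$. So Kerov's
theorem identifies the limit of $\sum_dw_d$ as $\sigma^2(f)$.

By \eqref{parts} and the treatment of $|x|\ge2$, for general $f$ we have
\[
\limsup\sum_dw_d\le C\Big(\int_{-2}^2|f'|\Big)^2 .
\]
Approximation by polynomials thus extends the identification to every $T_f$. Next consider $L^{(k_N)}$,
of angle $\phi$. The last assertion of Proposition~\ref{poisson} and a diagonal argument show that
\[
\limsup_n n^{-1}\Var\big(L^{(k_N)}(\Pi)-T_f(\Pi)\big)
\]
is arbitrarily small when $f$ increases smoothly from $0$ to $1$ in a short enough interval about
$2\cos\phi$. The form $\sigma^2$ is continuous on $L^2[-2,2]$. So the identification extends to every
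statistic, and Theorem~\ref{main} is proved.

For the corollary, the displayed variance is $\sigma^2(\mathbf 1_{(2\cos\phi,\infty)})$. By the corner
argument in Step 1 of Proposition~\ref{class}, applied to $\Pi$, the optimal antichains avoid a small
macroscopic square at the south-west corner, with high probability. Dually, the optimal chains avoid one
at the north-west corner. By (b) and the Mecke formula, the average of $d(x)$ tends to $1$ on the first
square and to $0$ on the second. Hence $w_1=n^{-1}\int(d-\bar d)^2$ is bounded away from zero. Along any
subsequence with $\theta>0$, the variance $v_N$ therefore exceeds Kerov's value by at least
$\theta w_1+o(1)$. \hfill$\square$

\end{document}
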